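# A Margulis lemma and a torus stability result for Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on an $n$-dimensional Ricci flow which has existed for time $T$, the loops of length at most $\varepsilon(n)\sqrt T$ at any point generate a virtually nilpotent group of rank at most $n$. If the rank is $n$, the manifold is a closed infranilmanifold and its curvature at time $T$ is at most $C(n)/T$. In particular, a closed flow whose diameter is small compared with $\sqrt T$ has first Betti number at most $n$, with equality only for the torus. These are the Ricci flow counterparts of the Gromov–Gallot bound and of Colding's torus theorem. The constants depend on no bound for curvature, volume or entropy, so the results apply to collapsed flows and to ancient flows.

## 1. Introduction

A Ricci flow is a solution of $\partial_tg=-2\,\mathrm{Ric}$ on a connected manifold $M^n$, $n\ge2$. Throughout, the metrics are complete and the curvature is bounded on compact time intervals. This is automatic when $M$ is closed, and no constant below depends on that bound.

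A flow which has existed for time $T$ need not satisfy any uniform lower Ricci bound. Nevertheless, below the scale $\sqrt T$ it shares several features with manifolds that do:

- its heat kernels satisfy the Euclidean Poincaré inequality [HN14] and concentrate at a dimensional rate [Bam20a];
- its Nash entropy controls volumes and yields an $\varepsilon$-regularity theorem [HN14, Bam20a];
- when the entropy is bounded below, its limits have a structure theory parallel to that of non-collapsed Ricci limit spaces [Bam20b].

Under a lower Ricci bound, much is also known in the *collapsed* case. Gromov [Gro81] and Gallot [Gal83] bounded the first Betti number, and Colding [Col97] and Cheeger–Colding [CC97] showed that the extremal manifolds are tori. Mondello–Mondino–Perales [MMP22] extended both results to RCD spaces. The Margulis lemma is due to Kapovitch–Wilking [KW11] (see also [FY92, BGT12]), and Naber–Zhang [NZ16] derived curvature bounds from maximal rank under two-sided Ricci bounds. Recent refinements such as [HHWZ26, CMS26] still assume a lower Ricci bound, and so does [HW20], where Ricci flow serves as a smoothing tool.

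To our knowledge, it has remained open whether these theorems hold for Ricci flows in general dimension, with the age of the flow in place of the curvature bound. We show that the Betti number bound, the torus theorem and virtual nilpotency all do.

For a flow on $[0,T]$ and $x\in M$, set
$$\Gamma_\varepsilon(x):=\big\langle\,[c]\in\pi_1(M,x)\ :\ \mathrm{length}_{g_T}(c)\le\varepsilon\sqrt T\,\big\rangle .$$
The *rank* of a finitely generated virtually nilpotent group is its Hirsch length, and $b_1(M):=\dim H_1(M;\mathbb Q)$. The first main result bounds both quantities.

**Theorem 1.1** (Margulis lemma and upper bound on $b_1$). *There are $\varepsilon(n),C(n)>0$ such that every Ricci flow $(M^n,(g_t)_{t\in[0,T]})$ satisfies the following.*

1. *For $x\in M$ and $\varepsilon\le\varepsilon(n)$, the group $\Gamma_\varepsilon(x)$ has a finite normal subgroup whose quotient contains a nilpotent subgroup of index at most $C(n)$. Moreover $\operatorname{rank}\Gamma_\varepsilon(x)\le n$.*
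2. *If $\operatorname{diam}(M,g_T)\le D$, then $b_1(M)\le C(n)e^{C(n)D^2/T}$. If also $2D\le\varepsilon(n)\sqrt T$, then $b_1(M)\le n$.*

Flat tori attain the bound $n$. Expanding hyperbolic metrics show that the scale $\sqrt T$ cannot be enlarged. The second main result describes the equality case.

**Theorem 1.2** (Torus stability for Ricci flows). *There is $C(n)$, and for each $\theta>0$ there is $\varepsilon=\varepsilon(\theta,n)\in(0,\varepsilon(n)]$, with the following property. Let $(M^n,(g_t)_{t\in[0,T]})$ be a Ricci flow with $\operatorname{rank}\Gamma_\varepsilon(x)=n$ for some $x\in M$. Then:*

1. *$M$ is closed and diffeomorphic to an infranilmanifold.*
2. *$|\mathrm{Rm}|(\cdot,T)\le C(n)/T$ on $M$, and $\operatorname{diam}(M,g_T)\le\theta\sqrt T$.*
3. *If $b_1(M)=n$, then $M$ is diffeomorphic to the torus $\mathbb T^n$.*

*The rank hypothesis holds whenever $b_1(M)=n$ and $2\operatorname{diam}(M,g_T)\le\varepsilon\sqrt T$.*

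The rate $1/T$ is attained by the homogeneous flows on Heisenberg nilmanifolds. One consequence of the theorem is that every Ricci flow on an exotic torus satisfies $\operatorname{diam}(g_t)\ge c(n)\sqrt t$ for as long as it exists. Letting $T\to\infty$ gives a rigidity statement.

**Corollary 1.3.** *Let $(M^n,(g_t)_{t\le0})$ be an ancient Ricci flow. Every finitely generated subgroup of $\pi_1(M)$ is virtually nilpotent of rank at most $n$. If one has rank $n$, then $M$ is closed and the flow is a constant flat metric. In particular $b_1(M)\le n$, with equality only for flat tori.*

The closest earlier result we know is Bamler's theorem that *non-collapsed* ancient flows have finite fundamental group [Bam21]. See also Ilmanen–Knopf [IK03] for diameter lower bounds when $b_1>0$, and Lott [Lot10] for collapsing three-dimensional flows under curvature and diameter bounds.

The first assertion of Corollary 1.3 can already be deduced from the known upper volume bounds [Zha12, Bam20a] by Milnor's argument [Mil68]. The first assertion of Theorem 1.1(1) is a short combination of [Bam20a] and [BGT12]. The main work lies in the sharp rank bound at finite time and in its equality case. Unlike [KW11], we do not remove the finite normal subgroup in Theorem 1.1.

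### 1.1. Outline of the arguments and organisation of the paper

We use the strategy of [MMP22], which goes back to Gromov and Colding:

- pass to a cover, and find $k^b$ disjoint balls of radius about $1/k$ in a ball of bounded radius, where $b$ is the rank;
- compare volumes to obtain $b\le n$;
- when $b=n$, show that the cover almost splits $n$ lines, hence is almost Euclidean.

The time slices of a Ricci flow satisfy neither Bishop–Gromov comparison nor an almost splitting theorem, and the compactness theory of [Bam20b] needs an entropy bound that we do not have. We therefore count balls at an earlier time, around the points where heat kernels concentrate. The count bounds the loss of Fisher information of the heat kernel. When $b=n$, this loss is small at some point and scale. We show that small loss forces the Nash entropy to be almost zero, with no a priori lower bound on it. This step plays the role of Colding's volume convergence.

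Section 2 collects the results we quote. Section 3 proves Theorem 1.1. Section 4 passes from Fisher information to entropy. Sections 5 and 6 prove Theorem 1.2 and Corollary 1.3. The appendix contains a lemma on measures used in Section 4.

## 2. Background

The letters $c,C$ denote positive constants depending only on $n$. We write $d_t$, $B_t$, $\mathrm{vol}_t$ for the distance, open balls and volume of $g_t$.

A flow is *normalised* if it is defined on $[-2,0]$. The maximum principle then gives $\mathrm{Scal}\ge-n/2$ on $[-1,0]$. Our statements are invariant under parabolic rescaling, so it suffices to treat normalised flows.

### 2.1. Heat kernels

Let $K(x,t;y,s)$ be the heat kernel of $\Box=\partial_t-\Delta_{g_t}$, and let $\nu_{x,t;s}=K(x,t;\cdot,s)\,d\mathrm{vol}_s$. These are probability measures, and
$$\nu_{x,t;s}=\int\nu_{w,t';s}\,d\nu_{x,t;t'}(w)\qquad(s<t'<t).$$
If $v$ is bounded with bounded derivatives, then $\frac d{dt}\int v\,d\nu_{x,0;t}=\int\Box v\,d\nu_{x,0;t}$. If $\Box u=0$, then $\Box|\nabla u|^2=-2|\nabla^2u|^2$.

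Apart from the Poincaré inequality, which is from [HN14], the next two theorems are from [Bam20a, Sections 2–6, 8 and 10]. They are stated there for closed manifolds and hold in our setting by [Bam21, Appendix A]. In both, the flow is normalised, $-1\le s<t\le0$, $\tau=t-s$ and $\nu=\nu_{x,t;s}$.

**Theorem 2.1.** *There is $H=H(n)\ge1$ such that the following hold.*

(a) *Some $z\in M$ satisfies $\int d_s(z,\cdot)^2d\nu\le H\tau$. Such a point is called a* centre *of $(x,t)$ at time $s$.*

(b) *The $1$-Wasserstein distance of $d_s$ satisfies $W_1(\nu_{x,t;s},\nu_{x',t;s})\le d_t(x,x')$.*

(c) *$\operatorname{Var}_\nu\varphi\le2\tau\int|\nabla\varphi|^2d\nu$ for Lipschitz $\varphi$.*

(d) *The Fisher information $I(v,v):=2\tau\int(\partial_vK/K)^2d\nu$, where the derivative is taken in $x$, satisfies $I(v,v)\le|v|^2$ for $v\in T_xM$.*

### 2.2. Entropy, volume and $\varepsilon$-regularity

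Write $K(x,t;\cdot,s)=(4\pi\tau)^{-n/2}e^{-f}$. The *Nash entropy* and the *Fisher deficit* are the scale-invariant quantities
$$\mathcal N_s(x,t):=\int f\,d\nu-\frac n2,\qquad \mathcal D_s(x,t):=n-\operatorname{tr}I\in[0,n].$$

**Theorem 2.2.** *The following hold.*

(a) *$\mathcal N_s(x,t)$ is non-positive and non-decreasing in $s$. Moreover $\tau\int|\nabla f|^2d\nu\le C$ and $\operatorname{Var}_\nu f\le C$.*

(b) *$|\nabla\mathcal N_s|\le C\tau^{-1/2}$ and $\Box\mathcal N_s=-\mathcal D_s/(2\tau)$.*

(c) *If $z$ is a centre of $(x,t)$ at time $s$, then $\mathrm{vol}_sB_s(z,\sqrt{2H\tau})\ge c\,e^{\mathcal N_s(x,t)}\tau^{n/2}$.*

(d) *If $t\ge-\frac12$ and $r\ge1$, then $\mathrm{vol}_tB_t(x,r)\le Ce^{Cr^2}e^{\mathcal N_{t-1/2}(x,t)}$.*

(e) *There is $\varepsilon_0(n)\in(0,1)$ with the following property. If $\mathcal N_s(x,t)\ge-\varepsilon_0$ and $r=\varepsilon_0\sqrt\tau$, then $|\mathrm{Rm}|(\cdot,t)\le r^{-2}$ on $B_t(x,r)$, and $\mathrm{vol}_tB_t(x,\rho)\ge c\rho^n$ for $\rho\le r$.*

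The identity in (b) follows from $\Box(-K\log K)=|\nabla K|^2/K$. Item (e) combines the $\varepsilon$-regularity and no local collapsing theorems. Integrating (b) gives, for $s<t'<0$,
$$\int\mathcal N_s(\cdot,t')\,d\nu_{x,0;t'}-\mathcal N_s(x,0)=\int_{t'}^0\Big(\int\mathcal D_s(\cdot,t)\,d\nu_{x,0;t}\Big)\frac{dt}{2(t-s)}.\tag{2.1}$$

### 2.3. Groups, almost flat manifolds and homogeneous flows

**Theorem 2.3** ([BGT12, Corollary 11.2]). *For each $\kappa\ge1$ there is $m\in\mathbb N$ with the following property. Let $\Gamma$ be generated by a finite symmetric set $S\ni1$. Suppose that a finite set $A\subset\Gamma$ satisfies $S^m\subset A$ and $|A^2|\le\kappa|A|$. Then there are a finite normal subgroup $F$ of $\Gamma$ and a subgroup $\Gamma_1\supset F$ of index at most $m$, such that $\Gamma_1/F$ is nilpotent of step and rank at most $m$.*

**Theorem 2.4.**

(a) ([Gro78, Ruh82]) *A closed $n$-manifold with $\max|\mathrm{Rm}|\cdot\operatorname{diam}^2\le c$ is diffeomorphic to an infranilmanifold.*

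(b) ([GL80]) *A closed infranilmanifold has no metric of positive scalar curvature.*

(c) ([BLS19]) *There is $C_h(n)$ such that every homogeneous Ricci flow on $[t_1,t_2]$ satisfies*
$$|\mathrm{Rm}|(t_2)\le C_h\max\big\{(t_2-t_1)^{-1},\ \mathrm{Scal}(t_2)-\mathrm{Scal}(t_1)\big\}.$$

## 3. Upper bound on the rank: $\operatorname{rank}\Gamma\le n$

In Sections 3, 5 and 6 we consider a normalised flow on a manifold $\hat M$ and a point $x\in\hat M$. A group $\Gamma$ acts on $\hat M$ freely and properly discontinuously, by isometries of every $g_t$. Set $|\gamma|:=d_0(x,\gamma x)$. We call $\Gamma$ *$\varepsilon$-generated* if it is generated by the finite set $S=\{\gamma:|\gamma|\le\varepsilon\}$.

After normalisation, $\Gamma_\varepsilon(x)$ acting on the universal cover is $\sqrt2\,\varepsilon$-generated. We begin with a substitute for volume comparison.

**Lemma 3.1.** *If $z$ is a centre of $(x,0)$ at time $s\in[-1,0)$, then*
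$$d_s(z,\gamma z)\le|\gamma|+2\sqrt H\qquad\text{for all }\gamma\in\Gamma.\tag{3.1}$$
*If $s=-\frac12$ and $E:=e^{\mathcal N_s(x,0)}$, then*
$$\mathrm{vol}_sB_s(z,\sqrt H)\ge cE,\qquad \mathrm{vol}_sB_s(z,r)\le Ce^{Cr^2}E\quad(r\ge1).\tag{3.2}$$

*Proof.* We have $\gamma_\sharp\nu_{x,0;s}=\nu_{\gamma x,0;s}$ and $W_1(\delta_z,\nu_{x,0;s})\le\sqrt H$. So (3.1) follows from Theorem 2.1(b) and the triangle inequality.

The lower bound in (3.2) is Theorem 2.2(c). For the upper bound, we use in turn the gradient bound on $\mathcal N$, identity (2.1) with $\mathcal D\le n$, and monotonicity:
$$\mathcal N_{-1}(z,-\tfrac12)\le\int\mathcal N_{-1}(\cdot,-\tfrac12)\,d\nu_{x,0;-1/2}+C\le\mathcal N_{-1}(x,0)+C\le\mathcal N_{-1/2}(x,0)+C .$$
Theorem 2.2(d) now gives the claim. $\square$

We next need a nilpotent version of Gromov's lattice lemma, as used in [MMP22, Section 3].

**Definition 3.2.** A *frame of rank $b$* in $\Gamma$ consists of:

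- subgroups $\Gamma_1\supset\dots\supset\Gamma_{q+1}$ of $\Gamma$;
- homomorphisms $p_j:\Gamma_j\to\mathbb R^{b_j}$ vanishing on $\Gamma_{j+1}$, with $b_1+\dots+b_q=b$;
- for each $j$, a set of $b_j$ elements of $\Gamma_j$ which $p_j$ maps to a basis.

These $b$ elements are the *elements of the frame*.

**Lemma 3.3.** *Let $\Gamma$ have a frame of rank $b\ge1$. Fix a time $s$, a point $y$ and $\rho>0$, and set $A:=\{\gamma:d_s(y,\gamma y)<2\rho\}$. One of the following alternatives holds.*

(i) *Every element of the frame has a positive power in $A$. Then, for each $k\in\mathbb N$, the ball $B_s(y,4bk\rho)$ contains $k^b$ points of $\Gamma y$ at mutual distance at least $2\rho$.*

(ii) *For some element $e$ of the frame, the points $e^my$, $m\in\mathbb Z$, are at mutual distance at least $2\rho$.*

*Proof.* If some element of the frame has no positive power in $A$, then (ii) holds. Otherwise the finite set $p_j(A\cap\Gamma_j)$ spans $\mathbb R^{b_j}$ for every $j$.

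Choose $a_{j,1},\dots,a_{j,b_j}\in A\cap\Gamma_j$ whose images have maximal absolute determinant. By Cramer's rule, every vector in $p_j(A\cap\Gamma_j)$ has all its coordinates in $[-1,1]$ with respect to this basis. For $m=(m_{j,i})\in\{0,\dots,k-1\}^b$ set
$$\gamma(m):=\prod_{j=1}^q\prod_{i=1}^{b_j}a_{j,i}^{2m_{j,i}},$$
with $j$ increasing from left to right. Then $d_s(y,\gamma(m)y)<4bk\rho$.

Let $m\ne m'$, and let $j$ be the first level at which they differ. The element $\gamma(m)^{-1}\gamma(m')$ lies in $\Gamma_j$, and its image under $p_j$ has coordinates $2(m'_{j,i}-m_{j,i})$. One of these has absolute value at least $2$. Hence this element is not in $A$, which proves (i). $\square$

The next proposition follows the way a Margulis lemma is derived from a packing bound in [BGT12].

**Proposition 3.4.** *There are $\varepsilon_1(n)>0$ and $L(n)\ge1$ with the following property. If $\Gamma$ is $\varepsilon$-generated and $\varepsilon\le\varepsilon_1$, then the conclusion of Theorem 2.3 holds with $m=m(n)$. Moreover, $\Gamma$ has a frame of rank $b=\operatorname{rank}\Gamma\le m$ whose elements satisfy $|e|\le L\varepsilon$.*

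*Proof.* Let $z$ be a centre of $(x,0)$ at time $s=-\frac12$. Put $\rho=1+\sqrt H$ and $A=\{\gamma:d_s(z,\gamma z)<2\rho\}$.

Choose a maximal family $\gamma_i\in A^2$ such that the points $\gamma_iz$ are at mutual distance at least $2\rho$. The balls $B_s(\gamma_iz,\rho)$ are disjoint, have equal volume, and lie in $B_s(z,5\rho)$. By (3.2) there are at most $\kappa(n)$ of them. Maximality gives $A^2\subset\bigcup_i\gamma_iA$, so $|A^2|\le\kappa|A|$. By (3.1), $S^m\subset A$ whenever $m\varepsilon\le1$. Thus Theorem 2.3 applies.

Let $\Gamma_j\subset\Gamma_1$ be the preimages of the terms of the lower central series of $\Gamma_1/F$. Let $p_j$ be the natural map from $\Gamma_j$ to $(\Gamma_j/\Gamma_{j+1})\otimes\mathbb R$. The dimensions of these spaces add up to $\operatorname{rank}\Gamma$.

Since $\Gamma_1$ has index at most $m$, it is generated by $\Gamma_1\cap S^{2m}$. The group $\Gamma_j/\Gamma_{j+1}$ is generated by iterated commutators of length $j\le m$ in these elements. We can therefore choose the frame inside $S^L$ with $L=L(n)$. $\square$

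For $\sigma\in(0,\frac12)$ define the averaged deficit
$$\bar{\mathcal D}(\sigma):=\int\mathcal D_{-1/2}\big(\cdot,\sigma-\tfrac12\big)\,d\nu_{x,0;\sigma-1/2}.$$
The following estimate is the heart of this section.

**Proposition 3.5.** *There is $C_1(n)>0$ with the following property. Let $k\ge2$ be an integer. Let $\Gamma$ be $\varepsilon$-generated of rank $b$, with $\varepsilon\le\varepsilon_1$ and $L\varepsilon k^b\le1$. Then*
$$\int_{1/(2k^2)}^{1/2}\bar{\mathcal D}(\sigma)\,\frac{d\sigma}{2\sigma}\le(n-b)\log k+C_1.\tag{3.3}$$

*Proof.* Since $\bar{\mathcal D}\le n$, we may assume $b\ge1$. Put $s=-\frac12$, $t'=s+\frac1{2k^2}$ and $\rho=\sqrt H/k$. Let $z$ be a centre of $(x,0)$ at time $s$. For $w\in\hat M$ set
$$a(w)^2:=\int d_s(z,\cdot)^2\,d\nu_{w,t';s}.$$
The reproduction formula gives $\int a^2\,d\nu_{x,0;t'}\le H$.

**Step 1.** *Counting.* Fix $w$, and let $y$ be a centre of $(w,t')$ at time $s$. Integrating the triangle inequality against $\nu_{w,t';s}$ gives $d_s(z,y)\le a(w)+\sqrt H$.

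Apply Lemma 3.3 at $y$. In case (i) we obtain $k^b$ separated orbit points within distance $4b\sqrt H\le C$ of $y$. In case (ii) we take the points $e^my$ with $0\le m<k^b$. They satisfy $|e^m|\le1$, so (3.1) gives
$$d_s(y,e^my)\le2d_s(z,y)+1+2\sqrt H.$$
In either case, $B_s(z,C(1+a(w)))$ contains $k^b$ disjoint translates of $B_s(y,\rho)$.

**Step 2.** *Comparing volumes.* By Theorem 2.2(c), each translate has volume at least $c\,e^{\mathcal N_s(w,t')}k^{-n}$. Using (3.2) and taking logarithms, we get
$$\mathcal N_s(w,t')-\mathcal N_s(x,0)\le(n-b)\log k+C\big(1+a(w)^2\big).$$
Integrate in $w$ against $\nu_{x,0;t'}$ and use (2.1). This gives (3.3). $\square$

**Proof of Theorem 1.1.** (1) The algebraic assertion is Proposition 3.4, which also gives $b\le m(n)$. Fix $k=k(n)$ with $\log k>C_1$, and take $\varepsilon(n)$ so small that Proposition 3.5 applies for every $b\le m(n)$. The left-hand side of (3.3) is non-negative, so $b\le n$.

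(2) The group $\pi_1(M,x)$ is generated by loops of $g_T$-length at most $2D$ [Gro81]. The second assertion therefore follows from (1), because rank does not increase under quotients.

For the first assertion, normalise the flow, and let $\hat M$ be the cover with deck group $\Gamma=H_1(M;\mathbb Z)/\mathrm{torsion}\cong\mathbb Z^b$. Let $z$ be a centre of $(x,0)$ at time $s=-\frac12$, and put $\rho=D+\sqrt H+1$. By (3.1), the set $A=\{\gamma:d_s(z,\gamma z)<2\rho\}$ generates $\Gamma$.

Choose $a_1,\dots,a_b\in A$ with maximal absolute determinant. As in Lemma 3.3, the $b+1$ points $z,a_1^2z,\dots,a_b^2z$ are at mutual distance at least $2\rho$. The balls of radius $\rho$ around them lie in $B_s(z,5\rho)$. Hence (3.2) gives $b+1\le Ce^{C\rho^2}$. $\square$

## 4. Construction of almost Euclidean coordinates

This section involves no group action. We construct almost linear solutions of the heat equation, in the spirit of the splitting maps of [Col97] and [Bam20b]. We then use the area formula to estimate the entropy. No lower bound on the entropy is assumed.

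**Theorem 4.1.** *For every $\delta>0$ there is $\eta=\eta(\delta,n)>0$ such that, on every normalised flow,*
$$\mathcal D_{-1}(x,0)\le\eta\quad\Longrightarrow\quad\mathcal N_{-1/4}(x,0)\ge-\delta .$$

*Proof.* Consider a sequence of pointed normalised flows with $\mathcal D_{-1}(x,0)\to0$. We suppress the index, write $\nu_t=\nu_{x,0;t}$, and let $o(1)$ denote quantities tending to zero along the sequence. It suffices to show that $\mathcal N_{-1/4}(x,0)\to0$ along a subsequence.

**Step 1.** *The coordinates.* Identify $(T_xM,g_0)$ with $\mathbb R^n$. Since $I\le\mathrm{Id}$ and $\operatorname{tr}I=n-o(1)$, we have $I=\mathrm{Id}+o(1)$.

Choose $\varphi_i\in C_c^\infty(M)$ within distance $o(1)$ of $2\,\partial_iK/K$ in $L^2(\nu_{-1})$, where $K=K(x,0;\cdot,-1)$. Let $u_i$ be the bounded solution of $\Box u_i=0$ with value $\varphi_i$ at time $-1$. Subtract a constant from $u_i$ so that $u_i(x,0)=0$. On each flow of the sequence, $u_i$ has bounded derivatives.

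Put $u=(u_1,\dots,u_n)$ and $u_\xi=\xi\cdot u$. For $|\xi|=1$ let $E_\xi(t)=\int|\nabla u_\xi|^2d\nu_t$. Then
$$E_\xi'(t)=-2\int|\nabla^2u_\xi|^2d\nu_t\le0.\tag{4.1}$$
Differentiating the heat kernel representation of $u_\xi$ gives $\partial_\xi u_\xi(x,0)=I(\xi,\xi)+o(1)$. Therefore $E_\xi(0)\ge1-o(1)$. On the other hand, $\Box u_\xi^2=-2|\nabla u_\xi|^2$ gives
$$2\int_{-1}^0E_\xi\,dt=\operatorname{Var}_{\nu_{-1}}(\xi\cdot\varphi)\le2I(\xi,\xi)+o(1)\le2+o(1).$$
As $E_\xi$ is non-increasing, it follows that $E_\xi=1+o(1)$ uniformly on $[-\frac12,0]$. By (4.1), the function $h(t):=\sum_i\int|\nabla^2u_i|^2d\nu_t$ satisfies
$$\int_{-1/2}^0h\,dt=o(1).\tag{4.2}$$

**Step 2.** *The Gram matrix.* Let $G_{ij}=\langle\nabla u_i,\nabla u_j\rangle$. For $t\in[-\frac12,0)$, the Poincaré inequality gives $\operatorname{Var}_{\nu_t}|\nabla u_\xi|\le h(t)$. Hence
$$\int\big||\nabla u_\xi|^2-E_\xi(t)\big|\,d\nu_t\le3\sqrt{E_\xi(t)\,h(t)} .$$
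Polarising, we obtain
$$\int|G-\mathrm{Id}|\,d\nu_t\le C\sqrt{h(t)}+o(1),\tag{4.3}$$
uniformly in $t$.

By (4.2) we can choose $\tau\in[\frac14,\frac12]$ with $h(-\tau)=o(1)$. Pass to a subsequence so that $\tau\to\tau_\infty$. From now on $\nu=\nu_{-\tau}$, and we write $K=(4\pi\tau)^{-n/2}e^{-f}$ for its density.

**Step 3.** *The law of $u$.* Let $\mu:=u(\cdot,-\tau)_\sharp\nu$, and let
$$\Phi(a):=(4\pi\tau_\infty)^{-n/2}e^{-|a|^2/4\tau_\infty}.$$
We claim that $\mu\to\Phi\,da$ in total variation.

For $\xi\in\mathbb R^n$ let $\psi(t)=\int e^{\mathrm iu_\xi}d\nu_t$. Then
$$\psi(0)=1,\qquad \psi'(t)=\int|\nabla u_\xi|^2e^{\mathrm iu_\xi}\,d\nu_t .$$
By (4.2) and (4.3), $\psi'-|\xi|^2\psi\to0$ in $L^1(-\frac12,0)$. So $\psi(-\tau)\to e^{-\tau_\infty|\xi|^2}$, and $\mu\to\Phi\,da$ weakly by Lévy's theorem.

Next, for $\phi\in C_c^\infty(\mathbb R^n)$, integration by parts at time $-\tau$ gives
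$$\sum_j\int(\partial_j\phi)(u)\,G_{ij}\,d\nu=-\int\phi(u)\big(\Delta u_i-\langle\nabla f,\nabla u_i\rangle\big)\,d\nu .$$
In the sense of distributions, this says that $\partial_i\mu=\beta_i+\sum_j\partial_jP_{ij}$, where
$$\beta_i=u_\sharp\big((\Delta u_i-\langle\nabla f,\nabla u_i\rangle)\,\nu\big),\qquad P_{ij}=u_\sharp\big((\delta_{ij}-G_{ij})\,\nu\big).$$
We have $\|P_{ij}\|=o(1)$ by (4.3). We also have $\|\beta_i\|\le C$, by the bounds on $h(-\tau)$, on $E_\xi$ and on $\int|\nabla f|^2d\nu$. The claim follows from Lemma 7.1.

**Step 4.** *The area formula.* Let $\varrho$ be the density of the absolutely continuous part of $\mu$, and let $J=\sqrt{\det G}$.

The set $\{J>0\}$ is a countable union of open sets $U$ on which $u$ is a diffeomorphism onto its image. The measure $u_\sharp(\nu|_U)$ has density $(K/J)\circ(u|_U)^{-1}$, and it is at most $\mu$. Therefore
$$K\le J\cdot\varrho(u)\qquad\nu\text{-a.e. on }\{J>0\}.$$

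By (4.3), $J\to1$ in $\nu$-probability. By Step 3, $\varrho(u)/\Phi(u)\to1$ in $\nu$-probability. Hence there are sets $\Omega$ with $\nu(\Omega)\to1$ on which $K\le(1+o(1))\Phi(u)$ uniformly. Equivalently,
$$f\ge\frac{|u|^2}{4\tau_\infty}-o(1)\quad\text{on }\Omega .$$
Truncating $|u|^2$ and using the weak convergence of $\mu$, we get
$$\liminf\int_\Omega f\,d\nu\ge\int\frac{|a|^2}{4\tau_\infty}\Phi(a)\,da=\frac n2 .$$
Finally, $\operatorname{Var}_\nu f\le C$ and the Cauchy–Schwarz inequality give
$$\Big|\int_\Omega f\,d\nu-\nu(\Omega)\Big(\mathcal N_{-\tau}(x,0)+\frac n2\Big)\Big|\le C\sqrt{1-\nu(\Omega)}=o(1).$$
Thus $0\ge\mathcal N_{-1/4}(x,0)\ge\mathcal N_{-\tau}(x,0)\ge-o(1)$. $\square$

## 5. Proof of Theorem 1.2, first claim

We return to the setting of Section 3 and write $Q=\hat M/\Gamma$. We first find one regular point.

**Proposition 5.1.** *There are $r_0(n)\in(0,1)$ and $\varepsilon_2(n)>0$ with the following property. If $\Gamma$ is $\varepsilon$-generated of rank $n$ and $\varepsilon\le\varepsilon_2$, then there are $t'\in(-\frac12,0)$ and $w\in\hat M$ such that:*

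(a) *$|\mathrm{Rm}|(\cdot,t')\le r_0^{-2}$ on $B_{t'}(w,r_0)$;*

(b) *$\mathrm{vol}_{t'}B_{t'}(w,\rho)\ge c\rho^n$ for $\rho\le r_0$;*

(c) *$d_{t'}(w,\gamma w)\le C$ whenever $|\gamma|\le1$.*

*Proof.* Let $\eta=\eta(\varepsilon_0,n)$ be given by Theorem 4.1. Fix $k=k(n)$ with $C_1/\log k<\eta/2$, and choose $\varepsilon_2$ so that Proposition 3.5 applies with $b=n$.

The measure $d\sigma/2\sigma$ has mass $\log k$ on $(\frac1{2k^2},\frac12)$. By (3.3), some $\sigma$ in this interval satisfies $\bar{\mathcal D}(\sigma)\le\eta/2$. Put $t'=\sigma-\frac12$, and let $z$ be a centre of $(x,0)$ at time $t'$.

By Markov's inequality, the set $\{\mathcal D_{-1/2}(\cdot,t')>\eta\}$ has $\nu_{x,0;t'}$-measure at most $\frac12$. The complement of $B_{t'}(z,2\sqrt H)$ has measure at most $\frac18$. Choose $w$ outside both sets. Then (c) follows from (3.1).

Apply Theorem 4.1 to the flow on $[t'-2\sigma,t']$, rescaled by $\sigma^{-1}$. This gives $\mathcal N_{t'-\sigma/4}(w,t')\ge-\varepsilon_0$. Theorem 2.2(e) now yields (a) and (b) with $r_0=\varepsilon_0/(4k)$. $\square$

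The next lemma concerns a single time slice. It combines Lemma 3.3 with the classical counting of fundamental domains (compare [Mil68, And90]).

**Lemma 5.2.** *There is $\Lambda(n)\ge1$ with the following property. Let $\Gamma$ have a frame of rank $n$, and suppose that alternative (i) of Lemma 3.3 holds at a point $w$ with radius $\rho$. Put $R=\Lambda\rho$. If $\mathrm{Ric}\ge-(n-1)R^{-2}$ on $B(w,2R)$, then $\operatorname{diam}Q\le R$.*

*Proof.* Let $\bar w$ be the image of $w$ in $Q$. Put
$$V(r)=\mathrm{vol}\,B(w,r),\qquad v(r)=\mathrm{vol}\,B(\bar w,r),\qquad \#(r)=\big|\{\gamma:d(w,\gamma w)<r\}\big|.$$
Using the Dirichlet domain at $w$, we have
$$V(r)\le\#(2r)\,v(r),\qquad\#(r)\,v(r)\le V(2r).$$

Let $\Lambda=10nk$, with $k$ to be chosen. Alternative (i) also holds with radius $2\rho$. It gives $k^n$ disjoint balls of radius $2\rho$ in $B(w,R)$, each containing $\#(2\rho)$ points of $\Gamma w$. So $\#(R)\ge k^n\#(2\rho)$. By Bishop–Gromov comparison,
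$$v(R)\le\frac{V(2R)}{\#(R)}\le\frac{Ck^nV(\rho)}{k^n\#(2\rho)}\le Cv(\rho).\tag{5.1}$$

Suppose some $q\in Q$ has $d(\bar w,q)=R/3$. Then $B(\bar w,\rho)$ lies in the annulus $B(q,R/3+\rho)\setminus B(q,R/3-\rho)$, and $B(q,R/3+\rho)\subset B(\bar w,R)$. Bishop–Gromov comparison at $q$ gives
$$v(\rho)\le C\frac\rho R\,v(R)\le\frac Ck\,v(R).$$
This contradicts (5.1) once $k=k(n)$ is large. Hence $Q\subset B(\bar w,R/3)$. $\square$

**Proposition 5.3.** *For every $\theta>0$ there is $\varepsilon>0$ with the following property. If $\Gamma$ is $\varepsilon$-generated of rank $n$, then $Q$ is closed, and at the time $t'$ of Proposition 5.1 we have*
$$\operatorname{diam}(Q,g_{t'})\le\theta,\qquad|\mathrm{Rm}|(\cdot,t')\le r_0^{-2}\ \text{ on all of }\hat M.$$

*Proof.* Choose $\rho$ with $\Lambda\rho=\min\{\theta,r_0/2\}$. Apply Lemma 3.3 at $(w,t')$ to the frame of Proposition 3.4.

Suppose that alternative (ii) holds for an element $e$. The balls $B_{t'}(e^mw,\rho)$ with $0\le m\le(L\varepsilon)^{-1}$ are then disjoint. By Proposition 5.1, each has volume at least $c\rho^n$ and lies in $B_{t'}(w,C)$. The latter ball has volume at most $C$, by Theorem 2.2(a),(d). Thus $c\rho^n\le CL\varepsilon$, which is false for small $\varepsilon$.

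So alternative (i) holds, and Lemma 5.2 gives the diameter bound. In particular $B_{t'}(w,r_0)$ projects onto $Q$, and the curvature bound is global. $\square$

**Proof of Theorem 1.2(1).** Take $\hat M$ to be the universal cover and $\Gamma=\Gamma_\varepsilon(x)$. Then $Q$ covers $M$. Hence $M$ is closed, and $\max|\mathrm{Rm}|\cdot\operatorname{diam}^2\le r_0^{-2}\theta^2$ at time $t'$. For small $\theta$, Theorem 2.4(a) applies. $\square$

## 6. Proof of Theorem 1.2, second and third claims

It remains to carry the estimates from time $t'$ to time $0$. The second claim follows from the next proposition by rescaling.

**Proposition 6.1.** *There is $A(n)$ with the following property. For every $\theta>0$ there is $\varepsilon>0$ such that, if $\Gamma$ is $\varepsilon$-generated of rank $n$, then $|\mathrm{Rm}|\le A$ on $\hat M\times[t',0]$ and $\operatorname{diam}(Q,g_0)\le\theta$.*

*Proof.* By the standard doubling time estimate on the closed manifold $Q$, there is $\delta=\delta(n)\in(0,1)$ such that $|\mathrm{Rm}|\le2r_0^{-2}$ at times in $[t',t'+\delta]\cap[t',0]$. Fix
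$$A>\max\{2r_0^{-2},\ 2C_h/\delta,\ nC_h\}.$$

**Step 1.** *The curvature bound.* Suppose it fails for a sequence of flows with $\varepsilon_j\to0$. Let $T_j\in(t_j'+\delta,0]$ be the first time after $t_j'$ at which $\max|\mathrm{Rm}|=A$.

On $[t_j',T_j]$ the metrics are mutually $e^{CA}$-bi-Lipschitz. By Proposition 5.3, $\operatorname{diam}Q_j\to0$ uniformly on this interval. By Proposition 5.1(b), the unit balls at $w_j$ in $\hat M_j$ have volume bounded below. Together with the curvature bound, this bounds the injectivity radius at $w_j$ from below.

By Shi's estimates and Hamilton's compactness theorem [Ham95], a subsequence of the flows
$$\big(\hat M_j,\ g_{j,T_j+t},\ w_j\big),\qquad t\in[-\delta/2,0],$$
converges smoothly to a complete Ricci flow. The $\Gamma_j$-orbits are $o(1)$-dense, so the limit is homogeneous. For the same reason, it has $|\mathrm{Rm}|(0)=A$.

For large $j$, $Q_j$ is an infranilmanifold by Theorem 2.4(a). By Theorem 2.4(b), it has a point of non-positive scalar curvature at time $T_j$. The limit therefore satisfies $\mathrm{Scal}(0)\le0$. It also satisfies $\mathrm{Scal}(-\delta/2)\ge-n/2$. Theorem 2.4(c) gives $A\le C_h\max\{2/\delta,n/2\}$, a contradiction.

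**Step 2.** *The diameter bound.* By Step 1, $\operatorname{diam}(Q,g_0)\le e^{CA}\operatorname{diam}(Q,g_{t'})$. We conclude by Proposition 5.3. $\square$

**Proof of Theorem 1.2(3) and of the last assertion.** By the first claim, $\pi_1(M)$ is torsion-free and virtually nilpotent of rank $n$. If $b_1(M)=n$, it surjects onto $\mathbb Z^n$. The kernel has rank zero, so it is finite and hence trivial. An infranilmanifold with fundamental group $\mathbb Z^n$ is diffeomorphic to $\mathbb T^n$.

If $2\operatorname{diam}(M,g_T)\le\varepsilon\sqrt T$, then $\Gamma_\varepsilon(x)=\pi_1(M,x)$. Its rank lies between $b_1(M)$ and $n$ by Theorem 1.1. So it equals $n$ when $b_1(M)=n$. $\square$

**Proof of Corollary 1.3.** Let $G\subset\pi_1(M,x)$ be finitely generated. Fix $t_0\le0$ and put $\varepsilon=\varepsilon(1,n)$. For all large $T$, the group $G$ is contained in the group $\Gamma_\varepsilon(x)$ of the flow on $[t_0-T,t_0]$. By Theorem 1.1, $G$ is virtually nilpotent of rank at most $n$.

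If its rank is $n$, then $M$ is closed and $|\mathrm{Rm}|(\cdot,t_0)\le C/T$ for all large $T$, by Theorem 1.2. So every $g_{t_0}$ is flat, and the flow is constant.

Finally, any $b$ loops that are independent in $H_1(M;\mathbb Q)$ generate a subgroup of rank at least $b$. This gives the assertion on $b_1$. $\square$

## 7. Appendix: a strong convergence lemma for measures

The following is a variant of Allard's strong constancy lemma [All86]. The proof by singular integrals is modelled on [DPR16], and we include it for completeness. We write $\|\cdot\|$ for the total variation norm.

**Lemma 7.1.** *Let $\mu_k$ be probability measures on $\mathbb R^n$ that converge weakly to a probability measure $\Phi\,da$. Suppose that*
$$\nabla\mu_k=\beta_k+\operatorname{div}P_k,$$
*where $\beta_k$ and $P_k$ are vector-valued and matrix-valued measures with $\sup_k\|\beta_k\|<\infty$ and $\|P_k\|\to0$. Then $\|\mu_k-\Phi\,da\|\to0$.*

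*Proof.* Let $\mathcal G\in W^{1,1}(\mathbb R^n)$ be the kernel of $(1-\Delta)^{-1}$. Taking the divergence of the equation gives
$$\mu_k=h_k-\operatorname{div}\operatorname{div}(\mathcal G*P_k),\qquad h_k:=\mathcal G*\mu_k-\sum_i\partial_i\mathcal G*\beta_{k,i}.$$
The functions $h_k$ are bounded in $L^1$ and equicontinuous under translations, so they are precompact in $L^1_{\rm loc}$. Since $\mu_k-h_k\to0$ as distributions, $h_k\to\Phi$ in $L^1_{\rm loc}$.

Let $\varrho_k$ be the density of the absolutely continuous part of $\mu_k$. The operators $\partial_i\partial_j(1-\Delta)^{-1}$ are of weak type $(1,1)$ [Ste70]. Apply this to mollifications of $P_k$ and let the mollification parameter tend to zero. Mollifications of $\mu_k-h_k$ converge almost everywhere to $\varrho_k-h_k$, so
$$\mathcal L^n\big(\{|\varrho_k-h_k|>\lambda\}\big)\le C\|P_k\|/\lambda\qquad(\lambda>0).$$
Hence $\varrho_k\to\Phi$ locally in measure. Both $\mu_k$ and $\Phi\,da$ have mass one, so dominated convergence gives
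$$\|\mu_k-\Phi\,da\|=2\int(\Phi-\varrho_k)^+\,da\to0.\qquad\square$$
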